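\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,times,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\myparagraph}[1]{\smallskip\noindent{\bf #1.}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathsf{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\title{Parallel Batch-Dynamic $k$-Clique Counting in Hypergraphs,\\ with Savings Polynomial in the Arity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper asks how far below exhaustive search one can count the $k$-cliques of an $n$-vertex $h$-uniform hypergraph, both from scratch and under batches of edge updates. For $h\ge3$, the first polynomial improvements over $n^k$ are very recent, and the explicit bound on what they save in the exponent is $2^{-\Theta(2^h)}$. Our main result replaces this doubly exponential dependence by a polynomial one. We count $k$-cliques deterministically in $O(n^{k-\eps})$ work and polylogarithmic depth, where $\eps=\Omega(1/h^6)$ for every $k>h$, and $\eps=\Omega(k/h^3)$ for large $k$. For large $k$ the method needs no fast matrix multiplication, and it solves Max-$h$-SAT on $N$ variables in $2^{N-\Omega(N/h^3)}$ time even when $h$ is as large as $N^{1/19}$. Our second result is a parallel batch-dynamic algorithm that improves polynomially on the trivial $n^{k-h}$ work per update whenever $k\ge2h$. This threshold is exact unless the online tensor--vector conjecture of Jin and Xu fails.
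\end{abstract}

\section{Introduction}

Clique counting is a central problem in the analysis of graphs and of relational data. In an $h$-uniform hypergraph every edge has $h$ vertices, and a $k$-clique is a set of $k$ vertices all of whose $h$-subsets are edges. Graphs are the case $h=2$. Larger arities arise when a join involves relations with more than two attributes, and $k=h+1$ gives the Loomis--Whitney joins, of which the triangle query is the smallest. They also arise inside graph algorithms, since one step of dynamic programming over a tree decomposition of width $h$ is a weighted clique count with $k=h+1$.

For graphs, matrix multiplication counts $k$-cliques in $n^{\omega k/3+O(1)}$ time~\cite{NP85,EG04}, where now $\omega\le9/4$~\cite{Ope26a}. For $h\ge3$, nothing polynomially faster than enumeration, or than worst-case optimal joins~\cite{NPRR18}, was known for a long time, and Lincoln, Vassilevska Williams and Williams~\cite{LVW18} conjectured that $n^{k-o(1)}$ time is necessary. Fischer~\cite{Fis26} and Alman, Li, Pant, Pratt and Williams~\cite{ALPPW26} recently refuted this for every $h$, and Chan et al.~\cite{CIMY26} did so for $h=3$.

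In the dynamic setting, Kara et al.~\cite{KNNOZ19} maintain the triangle count of an $m$-edge graph in $O(\sqrt m)$ amortized time. This is optimal under the online matrix--vector (OMv) conjecture~\cite{HKNS15}. Dhulipala, Liu, Shun and Yu~\cite{DLSY21}, whose paper is our starting point, match this bound with a \defn{batch-dynamic} algorithm, which processes a whole batch of updates in low depth. They also use matrix multiplication to beat the combinatorial update bound for $k>9$. Their results raise two questions that make sense in every arity. For which clique sizes does algebra make updates cheaper than enumeration, and by how much?

\myparagraph{The Dependence on the Arity}
The obstacle to a good answer is already present in the static problem. The algorithms of~\cite{Fis26,ALPPW26} hand part of the computation to a clique problem of smaller arity, and the saving decays quickly. For $k=h+1$, Alman et al.\ obtain time $O(n^{k-\eps})$ with $\eps=2^{-\Theta(2^h)}$. This is the best explicit dependence on $h$ that we know of. The resulting bound for Max-$h$-SAT on $N$ variables saves less than a factor of two once $h$ exceeds $\log\log N+O(1)$.

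\myparagraph{Other Related Work}
Liu et al.~\cite{LSYDS22} give batch-dynamic clique counting algorithms for graphs of low arboricity. Hanauer, Henzinger and Hua~\cite{HHH22} study four-vertex patterns. Assadi and Shah~\cite{AS25} speed up dynamic $4$-cycle counting by treating old edges algebraically and recent edges combinatorially, an idea that we also use.

The hyperclique algorithms above and the refutations of the Exponential Time Hypothesis~\cite{Cla26,Ope26b} write a count as a signed sum and choose a separate evaluation order for each term. We follow this paradigm. Identities that split a pair of equality tests in this way appear in Hrube\v{s}'s work on sums of squares~\cite{Hru24} and in~\cite{Cla26,Fis26}. In particular, \cite{Cla26} attains a compression factor $1/\sqrt2$ (see the account in~\cite{Maj26}), which is the value of our Lemma~\ref{lem:swap} at its balanced point. We need the very unbalanced end of that trade-off, and we prove the lemma from scratch.

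\myparagraph{Summary of Our Contributions}
We first give a static algorithm that uses no induction on the arity (Theorem~\ref{thm:static}). For all fixed $k>h\ge2$ it takes $O(n^{k-\eps})$ work and polylogarithmic depth, with
\[
\eps\ \ge\ \frac{1}{8h^2(h+2)^4}\quad\text{always},\qquad\text{and}\qquad \eps=\Omega(k/h^3)\quad\text{for } k\ge Ch^{5/2},
\]
where $C$ is an absolute constant. It follows that Max-$h$-SAT takes $2^{N-\Omega(N/h^3)}$ time for $h\le N^{1/19}$ (Corollary~\ref{cor:csp}). It also follows that homomorphisms from any pattern graph of treewidth $w$ can be counted in $n^{w+1-\Omega(1/w^6)}$ work (Corollary~\ref{cor:tw}).

We then give a batch-dynamic algorithm with $O(n^{k-h-\Omega(1/h^6)})$ amortized work per update and polylogarithmic depth per batch, for every $k\ge2h$ (Theorem~\ref{thm:dynamic}). For large $k$ its saving is again $\Omega(k/h^3)$. For $h<k<2h$, any polynomial saving would refute a generalization of the OMv conjecture (Theorem~\ref{thm:lower}).

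Our improvement is in the growth with $h$. We do not improve the static exponents for graphs, the $\sqrt m$ bound for dynamic triangles, or Fischer's $O(n^{3.9583})$ for $(k,h)=(4,3)$. The algorithms are not practical. The bounds for small $k$ use a rectangular matrix multiplication theorem from a recent preprint (Theorem~\ref{thm:rect}), while Theorem~\ref{thm:static}(b) and Corollary~\ref{cor:csp} do not.

\section{Preliminaries}\label{sec:prelims}

Hypergraphs are $h$-uniform with vertex set $[n]$, $n\ge2$, and are stored as adjacency arrays. A \defn{clique sum} with parameters $k>h\ge2$ is given by an integer table $A_S:[n]^S\to\mathbb Z$ for each $h$-subset $S\subseteq[k]$. Its value is
\[
Z=\sum_{x\in[n]^k}\ \prod_S A_S(x_S).
\]
Its \defn{marginal} on a set $S_0$ of at most $h$ coordinates lists, for each value of $x_{S_0}$, the corresponding part of the sum. A factor on fewer than $h$ variables can be multiplied into one of the tables. If every table is the adjacency array of a hypergraph, then $Z$ is $k!$ times its number of $k$-cliques. Throughout, we write
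\begin{equation}\label{eq:params}
g=\Big\lfloor\frac{k}{h+1}\Big\rfloor,\qquad
\theta=\frac1{h+2},\qquad
\kappa=\frac{g\theta^2}{2},\qquad
\eps(k,h)=\min\Big\{\frac\kappa2,\ \frac{\kappa^2(k-h)}{2h^2}\Big\}.
\end{equation}
Note that $g\le k/3$ and $\eps(k,h)\le g\le k-h$. The function $\eps(k,h)$ is nondecreasing in $k$. It equals $1/(8h^2(h+2)^4)$ at $k=h+1$, and it equals $\kappa/2=\Theta(k/h^3)$ for $k\ge Ch^{5/2}$.

We measure parallel algorithms by their \defn{work} (number of operations) and \defn{depth} (longest chain of dependent operations), on words of $O(\log n)$ bits. All of our algorithms are deterministic. Logarithms are binary, $\widetilde O$ hides polylogarithmic factors, and $k,h$ are constants unless we say otherwise.

Let $p(j)$ be the number of partitions of the integer $j$. We use the classical bounds $e^{c\sqrt j}/(j+1)^{O(1)}\le p(j)\le e^{c\sqrt j}$, where $c=\pi\sqrt{2/3}$~\cite{HR18}.

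Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix over $\mathbb Q$. It is symmetric and homogeneous in its arguments, and is the same over every field of characteristic zero~\cite{BCS97}. The following theorem is due to Amanov, van den Berg and Zuiddam, who build on~\cite{Ope26a}.

\begin{theorem}[\cite{ABZ26}]\label{thm:rect}
For all $a,b>0$, we have $\omega\big(a,b,\frac{ab}{a+b}\big)=a+b$.
\end{theorem}

Cutting the last dimension into blocks gives, for all $L,s>0$,
\begin{equation}\label{eq:rect}
\omega(L,s,s)\ \le\ L+s+\Big(s-\frac{Ls}{L+s}\Big)\ =\ L+s+\frac{s^2}{L+s}.
\end{equation}
Any larger exponent is achieved by recursing on one fixed bilinear identity. This recursion has depth $O(\log n)$, as in~\cite{DLSY21}, and is valid modulo all but finitely many primes.

\section{Technical Overview}

\subsection{Static $k$-Clique Counting via Traces}

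\myparagraph{High-Level Approach}
We replace each variable by a vector space of dimension $d\approx\sqrt n$, which we call a \defn{wire}. Each table becomes a linear operator on $h$ of the $k$ wires, and the clique sum becomes the trace of the product of these operators. Such a trace can be computed by carrying a $d^k\times d^k$ matrix through the product. This matrix has about $n^k$ entries, so nothing has been gained yet. However, a trace can be made cheaper in two ways. If any one factor has low rank, we start the product there and carry a matrix with fewer rows all the way around. If some wires never interact with the others, we compute two smaller traces.

Split the wires into $h+1$ blocks. Every table misses some block, so the product has $h+1$ phases, and in each phase one block is idle. We keep the idle block in a fixed register, and swap a new block into that register between phases. These swaps are then the only interaction between the register and the other wires.

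\myparagraph{Where the Polynomial Dependence Comes From}
We write the swap of two wires as a sum of polylogarithmically many pieces. Every piece has rank at most about $d^{2-\theta^2}$, or is a sum of at most about $d^{2\theta}$ operators that act on the two wires separately. A piece of the first kind gives the first saving. If all $h+1$ swaps on a register wire are of the second kind, then detaching the wire costs a factor $d^{2\theta(h+1)}$ and saves a factor $d^2$. Taking $\theta=1/(h+2)$, we win in both cases. The gain is $d^{\theta^2}$ for each of the $g\approx k/h$ register wires.

Applying an operator on $h$ wires costs more than the size of the carried matrix. This overhead is negligible for large $k$. For small $k$, we put only a fraction of each variable on its wire. The gain is linear in that fraction, while by~\eqref{eq:rect} the overhead is quadratic.

\subsection{Parallel Batch-Dynamic $k$-Clique Counting}

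\myparagraph{Incorporating Batching and Parallelism}
An update fixes $h$ vertices of a clique. If $k>2h$, more than $h$ vertices remain, and the static algorithm applies to each update independently. If $k=2h$, even reading the remaining instance takes $n^{k-h}$ work. We therefore store all answers for a slightly outdated hypergraph, and correct them using a sparse list of pending changes. When many pending edges share a set of vertices, we commit them together with one static computation.

\myparagraph{Optimality of the Threshold}
Distinct edges share at most $h-1$ vertices, so such a commit leaves at least $k-h+1$ free vertices. The static algorithm needs this number to exceed $h$, which means $k\ge2h$. For smaller $k$, the same configuration encodes an online tensor--vector product.

\section{Decomposing the Swap Operator}\label{sec:swap}

Let $\X$ be the operator on $\mathbb Q^d\otimes\mathbb Q^d$ that exchanges the two factors. The \defn{Schmidt rank} of an operator on this space is the least number of products $G\otimes G'$ that sum to it. Both the rank and the Schmidt rank of $\X$ are $d^2$.

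\begin{lemma}\label{lem:swap}
For every $d\ge2$ there are $\ell=O(\log^2d)$, $\lambda=(2\log d)^{O(1)}$, and rational matrices with $\X=\X_0+\dots+\X_{4\ell}$ such that, for $\xi=j/(4\ell)$,
\[
\X_j\ \text{ has rank at most }\ \lambda d^{\,2\sqrt{\xi}}\quad\text{and Schmidt rank at most }\ \lambda d^{\,2\sqrt{1-\xi}}.
\]
For all but $\lambda d$ primes, these matrices and both kinds of factorization are defined modulo the prime. Given a prime, we can compute them, or detect that the prime is exceptional, with $\lambda d^6$ operations and depth $\lambda$.
\end{lemma}

The construction is the four-point function of a free boson, and the expansions below are its operator product expansions (see, e.g.,~\cite{Kac98}). No background in that subject is needed.

\begin{proof}
Let $\ell$ be least with $p(\ell)\ge d$. Then $\ell=O(\log^2d)$ and $e^{c\sqrt\ell}\le d\,\ell^{O(1)}$. Take indeterminates $u_i,u_i',v_i,v_i'$ for $1\le i\le\ell$. For a partition $\alpha$, write $u^\alpha=u_{\alpha_1}u_{\alpha_2}\cdots$, and call $|\alpha|=\alpha_1+\alpha_2+\cdots$ the \emph{weight} of this monomial. For a parameter $z\notin\{0,1\}$, define four rational functions of $w$:
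\[
\phi_v=\sum_iv_iw^{-i},\qquad
\phi_u=\sum_iu_i(w-z)^{-i},\qquad
\phi_{u'}=\sum_iu_i'(1-w)^{-i},\qquad
\phi_{v'}=\sum_iv_i'w^{i}.
\]
Their only poles are at $0$, $z$, $1$ and $\infty$, respectively. For two of them, let $\langle\phi,\psi\rangle$ be the residue of $\phi\,d\psi$ at the pole of $\phi$. This pairing is symmetric, because the two residues of $\phi\,d\psi$ sum to zero and $d(\phi\psi)$ has no residues. Direct computation gives
\begin{align*}
\langle\phi_u,\phi_{u'}\rangle&=\sum_{i,j}\Lambda_{ij}\,u_iu_j'\,(1-z)^{-i-j}, &
\langle\phi_v,\phi_{v'}\rangle&=\sum_i i\,v_iv_i',\\
\langle\phi_u,\phi_v\rangle&=\sum_{i,j}\mu_{ij}\,u_iv_j\,z^{-i-j}, &
\langle\phi_u,\phi_{v'}\rangle&=\sum_{i,j}\mu'_{ij}\,u_iv_j'\,z^{j-i},
\end{align*}
where $\Lambda_{ij}=\frac{(i+j-1)!}{(i-1)!\,(j-1)!}$ and $\mu_{ij},\mu_{ij}'$ are integers. The other two pairings do not involve $z$. Let $Q$ be the sum of all six pairings. For partitions $\alpha,\alpha',\beta,\beta'$ of $\ell$, define
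\[
F(z)[\alpha,\alpha',\beta,\beta']=\text{the coefficient of }u^\alpha u'^{\alpha'}v^\beta v'^{\beta'}\text{ in }e^{Q}.
\]
The entries of $F$ are rational functions of $z$ with no poles outside $\{0,1,\infty\}$. We examine these three points. Each entry involves only finitely many powers of $Q$, so the series manipulations below are absolutely convergent.

\emph{Expansion at $0$.} Let $|z|<1$. The four pairings between $\{\phi_u,\phi_v\}$ and $\{\phi_{u'},\phi_{v'}\}$ add up to the integral of $(\phi_u+\phi_v)\,d(\phi_{u'}+\phi_{v'})/(2\pi\sqrt{-1})$ over a circle in the annulus $|z|<|w|<1$. This integral equals $\sum_{r\ge1}r\,a_rb_r$, where in that annulus
\[
a_r=[w^{-r}](\phi_u+\phi_v)=v_r+\sum_i\binom{r-1}{i-1}u_iz^{r-i},\qquad b_r=[w^r](\phi_{u'}+\phi_{v'}),
\]
and indeterminates with index above $\ell$ are zero. Hence
\[
e^Q=\sum_\nu\gamma_\nu\,\big(e^{\langle\phi_u,\phi_v\rangle}a^\nu\big)\big(e^{\langle\phi_{u'},\phi_{v'}\rangle}b^\nu\big).
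\]
Here $\nu$ ranges over all partitions, and $\gamma_\nu=\prod_r r^{m_r}/m_r!$ if $\nu$ has $m_r$ parts equal to $r$. The second bracket involves only $u'$ and $v'$. Give $u_i$ and $v_i$ degree $i$, and give $z$ degree $1$. Then the first bracket is homogeneous of degree $|\nu|$, so its coefficient of $u^\alpha v^\beta$ is a constant times $z^{|\nu|-2\ell}$. Therefore
\begin{equation}\label{eq:zero}
z^{2\ell}F(z)=\sum_{j\ge0}z^jF_j,
\end{equation}
where $F_j$ has rank at most $p(j)$ as a matrix with rows $(\alpha,\beta)$ and columns $(\alpha',\beta')$.

\emph{Expansion at $\infty$.} Let $|z|>1$, and argue in the same way in the annulus $1<|w|<|z|$. It separates $\{\phi_v,\phi_{u'}\}$, which do not involve $z$, from $\{\phi_u,\phi_{v'}\}$. In this annulus,
\[
[w^r](\phi_u+\phi_{v'})=v_r'+\sum_i(-1)^i\binom{r+i-1}{r}u_iz^{-r-i}.
\]
Give $u_i$ degree $-i$, give $v_i'$ degree $i$, and give $z$ degree $-1$. The displayed coefficient then has degree $r$, and $\langle\phi_u,\phi_{v'}\rangle$ has degree $0$. In the term indexed by $\nu$, the monomial $u^\alpha v'^{\beta'}$ therefore carries the power $z^{-|\nu|}$. So
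\begin{equation}\label{eq:inf}
F(z)=\sum_{j\ge0}z^{-j}F_j',
\end{equation}
where $F_j'$ has rank at most $p(j)$ as a matrix with rows $(\alpha,\beta')$ and columns $(\alpha',\beta)$.

\emph{The pole at $1$.} Only $\langle\phi_u,\phi_{u'}\rangle$ is singular at $z=1$. A monomial of its exponential with weight $i$ in $u$ and weight $i'$ in $u'$ carries the factor $(1-z)^{-i-i'}$. So $F$ has a pole of order at most $2\ell$. That order is reached only when $i=i'=\ell$, in which case the only other pairing that can contribute is $\langle\phi_v,\phi_{v'}\rangle$. Thus $G(z)=z^{2\ell}(1-z)^{2\ell}F(z)$ is regular at $1$, and
\[
G(1)[\alpha,\alpha',\beta,\beta']=B[\alpha,\alpha']\cdot\gamma_\beta\,[\beta=\beta'],
\]
where $B[\alpha,\alpha']$ is the coefficient of $u^\alpha u'^{\alpha'}$ in $\exp(u^{\top}\Lambda u')$.

The matrix $B$ is invertible. Indeed, $\Lambda$ is the Gram matrix of the functions $t^{i-1}/(i-1)!$ for the measure $te^{-t}dt$ on $(0,\infty)$, so $\Lambda=J^\top J$ for an invertible real matrix $J$. Then $\exp(u^\top\Lambda u')$ is a combination, with positive coefficients, of the products $f(Ju)f(Ju')$ over all monomials $f$. The polynomials $f(Ju)$ form a basis in each degree. So the coefficient matrix of $\exp(u^\top\Lambda u')$ is positive definite, and $B$ is a principal submatrix of it.

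\emph{The decomposition.} By~\eqref{eq:zero} and~\eqref{eq:inf}, $G(z)=\sum_{j=0}^{4\ell}G_jz^j$ is a polynomial. Moreover, $G_j$ is a linear combination of $F_0,\dots,F_j$, and also a linear combination of $F'_0,\dots,F'_{4\ell-j}$. Apply $B^{-1}$ to the index $\alpha'$ of $G_j$, divide by $\gamma_{\beta'}$, and restrict all four indices to the same $d$ partitions. None of these steps increases either of the two ranks. Let $\X_j$ be the result, viewed as an operator with rows $(\alpha,\beta)$ and columns $(\beta',\alpha')$.

Since $\sum_jG_j=G(1)$, the sum of the $\X_j$ has entries $[\alpha=\alpha'][\beta=\beta']$, so it equals $\X$. The rank of $\X_j$ is at most $\sum_{i\le j}p(i)$. The first tensor factor carries the indices $(\alpha,\beta')$, so the Schmidt rank is at most $\sum_{i\le4\ell-j}p(i)$. The stated bounds follow from $p(i)\le(e^{c\sqrt\ell})^{\sqrt{i/\ell}}$.

\emph{Computation.} The factors in~\eqref{eq:zero} and~\eqref{eq:inf} are coefficients of the brackets at $z=1$. Truncated at weight $\ell$ in each of its two sets of indeterminates, a bracket has $d^2\ell^{O(1)}$ coefficients. There are $d^2\ell^{O(1)}$ partitions with $|\nu|\le4\ell$. Schoolbook multiplication therefore computes all factors with $d^6\ell^{O(1)}$ operations and depth $\ell^{O(1)}$. Berkowitz's algorithm~\cite{Ber84} inverts $B$ within the same bounds. A prime is exceptional only if it is at most $4\ell$ or divides $\det(\ell!\,B)$, which is a nonzero integer with $d\,\ell^{O(1)}$ bits.
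\end{proof}

\section{Static $k$-Clique Counting via Traces}\label{sec:static}

This section proves our main result. The parameters are those of~\eqref{eq:params}.

\begin{theorem}\label{thm:static}
Let $k>h\ge2$.
\begin{enumerate}[label=(\alph*),topsep=2pt,itemsep=0pt]
\item For fixed $k$ and $h$, a clique sum with $O(\log n)$-bit entries, and any of its marginals, can be computed in $O(n^{k-\eps(k,h)})$ work and polylogarithmic depth.
\item For arbitrary $k$ and $h$, a clique sum with $b$-bit entries can be computed without fast matrix multiplication in time $n^{k-\kappa+h/2}\cdot2^{O(k^2\sqrt{\log n})}\cdot b^{O(1)}$. The hidden constants are absolute.
\end{enumerate}
\end{theorem}

\subsection{From Clique Sums to Traces}

We first test equality of many copies of a variable by a trace of matrices whose dimension is about the square root of its range. This is the construction of Behrend~\cite{Beh46} and Ruzsa and Szemer\'edi~\cite{RS78}; see also~\cite{VC17}.

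\begin{lemma}\label{lem:ring}
For all $n',r\ge2$ there are $d\le\sqrt{n'}\,(2r)^{O(\sqrt{\log n'})}$ and explicit $d\times d$ matrices $E_s(a)$, for $s\in[r]$ and $a\in[n']$, such that
\[
\tr\big(E_1(a_1)\cdots E_r(a_r)\big)=[a_1=\dots=a_r].
\]
Each $E_s(a)$ has one nonzero entry, which equals $1$, and for fixed $s$ its position determines $a$.
\end{lemma}

\begin{proof}
Let $t=\lceil\sqrt{\log n'}\rceil+1$ and $q=\lceil n'^{1/(2t-2)}\rceil$. At least $q^{t-2}/t$ vectors in $\{0,\dots,q-1\}^t$ have the same Euclidean norm. Read them as integers in base $rq$, obtaining a set $W\subseteq[0,N)$ with $N=(rq)^t$. Suppose that $v_1+\dots+v_{r-1}=(r-1)v_r$ with all $v_s\in W$. There are no carries, so the equation holds for the vectors. They lie on a sphere, so they are all equal.

Since $N|W|\ge q^{2t-2}\ge n'$, we can represent the values $a$ by distinct pairs $(u,v)$ with $0\le u<N$ and $v\in W$. Let $d=rN$. For $s<r$, put the nonzero entry of $E_s(a)$ at $(u+(s-1)v,\ u+sv)$. For $s=r$, put it at $(u+(r-1)v,\ u)$. The trace is $1$ if the $r$ positions form a closed walk, and $0$ otherwise. A closed walk forces $v_1+\dots+v_{r-1}=(r-1)v_r$. So all $v_s$ are equal, and then so are all $u_s$. Conversely, equal pairs give a closed walk.
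\end{proof}

Fix a parameter $\rho\in(0,1]$, and let $n'=\lceil n^\rho\rceil$ and $m=\lceil n^{1-\rho}\rceil$. After padding the tables with zeros, write each variable as $x_j=(y_j,a_j)\in[m]\times[n']$.

Choose disjoint \defn{blocks} $I_1,\dots,I_{h+1}\subseteq[k]$ of size $g$. Every $h$-set $S$ is disjoint from some block $I_i$; assign it to one such \defn{phase} $i$. Order the sets $S$ by phase. Each $j\in[k]$ lies in $r=\binom{k-1}{h-1}\ge2$ of the sets. Let $\iota(j,S)$ be the position of $S$ among them in our order.

Take $d$ and $E_s$ from Lemma~\ref{lem:ring}, and call the factors of $(\mathbb Q^d)^{\otimes k}$ wires. A \defn{gate} is an operator that acts on at most $h$ wires, is the identity on the others, and depends on at most $h$ coordinates of $y\in[m]^k$. For each $S$, define the gate
\[
\Gamma_S(y)=\sum_{a\in[n']^S}A_S(y_S,a)\ \bigotimes_{j\in S}E_{\iota(j,S)}(a_j)
\]
on the wires in $S$. It is obtained by copying the table entries to distinct positions of a zero matrix. Let $M_i(y)$ be the ordered product of the gates of phase $i$. Expanding the product and applying Lemma~\ref{lem:ring} to each wire gives
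\begin{equation}\label{eq:trace}
Z=\sum_{y\in[m]^k}\tr\big(M_1(y)M_2(y)\cdots M_{h+1}(y)\big).
\end{equation}

For $i\ge2$, let $Y_i$ exchange the blocks $I_1$ and $I_i$, wire by wire. We call it a \defn{layer}; it consists of $g$ disjoint copies of $\X$. Since the gates of $M_i$ avoid $I_i$, the operator $M_i'=Y_iM_iY_i$ is a product of gates that avoid $I_1$. The operator $Y_i'=Y_iY_{i+1}Y_i$ exchanges $I_i$ and $I_{i+1}$, so it too is a product of gates that avoid $I_1$. Using $M_i=Y_iM_i'Y_i$ and $Y_iY_{i+1}=Y_i'Y_i$, we obtain
\begin{equation}\label{eq:layers}
M_1M_2\cdots M_{h+1}=M_1\,Y_2\ \Big(\prod_{i=2}^{h}M_i'\,Y_i'\,Y_i\Big)\ M_{h+1}'\,Y_{h+1}.
\end{equation}
The right-hand side contains exactly $h+1$ layers, and nothing else in it touches $I_1$.

\subsection{Our Algorithm}

The algorithm evaluates traces with the following procedure, which we call a \defn{sweep}.

\begin{lemma}\label{lem:sweep}
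Let $\Gamma_1,\dots,\Gamma_q$ be gates on a set of at least $h$ wires of total dimension $D$. Let $U$ and $U'$ be $R\times D$ and $D\times R$ matrices. The sum
\[
\sum_{y\in[m]^k}\tr\big(U\,\Gamma_1(y)\cdots\Gamma_q(y)\,U'\big)
\]
is linear in the entries of each gate. The sum, and its coefficients with respect to any one gate, can be computed in $O(q)$ rounds. Each round consists of $m^h$ independent matrix products with dimensions $m^{k-h}RD/d^h$, $d^h$ and $d^h$, in some order, together with linear-size rearrangements and sums.
\end{lemma}

\begin{proof}
Pad each gate to exactly $h$ wires and $h$ coordinates of $y$. Maintain the matrices $U\Gamma_1(y)\cdots\Gamma_i(y)$ for all $y$. To apply the next gate, fix the $h$ coordinates of $y$ on which it depends. View the corresponding entries as one matrix, with columns indexed by the gate's wires and rows indexed by everything else, and multiply it by the $d^h\times d^h$ matrix of the gate.

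Do this from the left up to the chosen gate, and symmetrically from the right. The coefficient of entry $(e,e')$ of the chosen gate is the inner product of column $e$ of the left matrix with row $e'$ of the right matrix. One more round computes all of these coefficients, and they determine the sum.
\end{proof}

\begin{algorithm}[Computing a clique sum]\label{alg:static}
\leavevmode
\begin{enumerate}[label=(\textbf{\arabic*}),topsep=2pt,itemsep=2pt]
\item Choose the smallest primes that are not exceptional for Lemma~\ref{lem:swap} or for the matrix multiplication routine, until their product exceeds twice an upper bound on the absolute values of the outputs. Run steps (2)--(4) modulo each prime.
\item Build the gates in~\eqref{eq:layers}. Replace each of the $g(h+1)$ copies of $\X$ in the layers by $\sum_j\X_j$, and expand. A \defn{term} chooses one piece $\X_j$ for each copy. For a layer of a term, let $\bar\xi$ be the average of $j/(4\ell)$ over its $g$ pieces.
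\item In parallel, evaluate every term in which some layer has $\bar\xi\le1-\theta^2$. Write that layer as $U'U$, using the rank factorizations of its pieces and the identity on the remaining wires. Rotate the trace so that it begins with $U$ and ends with $U'$, and perform one sweep.
\item In parallel, evaluate every other term. Expand all of its pieces by their Schmidt factorizations. Each summand is the tensor product of an operator on $I_1$ and an operator on the other wires. Compute the trace of the first wire by wire, and the trace of the second by a sweep with $U=U'$ equal to the identity.
\item Add up the terms and apply the Chinese remainder theorem.
\end{enumerate}
\end{algorithm}

The algorithm is correct by~\eqref{eq:trace}, \eqref{eq:layers} and linearity. In step (4), the operator on $I_1$ does not depend on $y$ or on the tables, so its trace is a scalar multiplier. To obtain the marginal on an $h$-set $S_0$, we collect the coefficients with respect to the gate of $S_0$, and multiply each entry of $A_{S_0}$ by its coefficient. Smaller marginals follow by summation.

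\subsection{Analysis}

We first show that both kinds of term need fewer than $d^{2k}$ entries for each $y$.

\begin{lemma}\label{lem:size}
A term in step (3) uses one sweep, with $RD\le\lambda^kd^{2k-g\theta^2}$. A term in step (4) uses at most $\lambda^kd^{2g-2g\theta}$ sweeps, with $RD=d^{2k-2g}$. In both cases, the sum of $RD$ over the sweeps of the term is at most $\lambda^kd^{2k-g\theta^2}$.
\end{lemma}

\begin{proof}
In step (3), Lemma~\ref{lem:swap} and concavity of the square root bound the product of the ranks of the $g$ pieces by
\[
\lambda^gd^{\,2g\sqrt{\bar\xi}}\le\lambda^gd^{\,2g\sqrt{1-\theta^2}}\le\lambda^gd^{\,2g-g\theta^2}.
\]
The other $k-2g$ wires contribute $d^{k-2g}$ to $R$, and $D=d^k$.

In step (4), every layer has $1-\bar\xi<\theta^2$. By concavity again, the product of the Schmidt ranks in a layer is at most $\lambda^gd^{2g\theta}$. There are $h+1$ layers, and $(h+1)\theta=1-\theta$, which gives the number of summands. Each sweep runs on $k-g$ wires, so $R=D=d^{k-g}$. The last claim holds because $2\theta\ge\theta^2$.
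\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
There are at most $(4\ell+1)^k$ terms, and every sweep has $O(2^k)$ gates. In step (4), the trace on $I_1$ costs $O(kd^3)$ per summand. This is dominated by the sweep, since $RD\ge d^{2h}\ge d^4$. Finding the primes and computing the decompositions costs $d^7\lambda^{O(1)}$ times a polynomial in the bit length of an output.

For (b), take $\rho=1$. Then $m=1$, and $d\le\sqrt n\cdot2^{O(k\sqrt{\log n})}$ because $r\le2^k$. With schoolbook multiplication, a round costs $O(RD\,d^h)$. By Lemma~\ref{lem:size}, the number of operations per prime is
\[
2^{O(k)}(\ell\lambda)^k\,d^{\,2k-g\theta^2+h}\ \le\ n^{k-\kappa+h/2}\cdot2^{O(k^2\sqrt{\log n})}.
\]
The output has $O(2^kb+k\log n)$ bits, and this also bounds the number of primes. Since $k-\kappa+h/2\ge7/2$, step (1) is within the bound.

For (a), take $\rho=\min\{1,\kappa(k-h)/h^2\}$, so that $\eps(k,h)=\rho\kappa/2$. Now $d=n^{\rho/2+o(1)}$, and the numbers of terms and primes are polylogarithmic. After padding with zeros, a sweep has $RD=d^{2k-f}n^{o(1)}$, where $f=g\theta^2$ in step (3) and $f=2g$ in step (4). Up to $o(1)$, its matrix products have exponents $(L,s,s)$, where
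\[
s=\frac{\rho h}{2},\qquad L=(1-\rho)(k-h)+\frac\rho2(2k-f-h)=k-h+\frac\rho2(h-f).
\]
We have $L>0$ because $f\le2g\le2(k-h)$. Also $f/2-h\le g-h\le(k-h)/3$, so $L+s\ge\frac23(k-h)$. Therefore
\[
\frac{s^2}{L+s}\le\frac{3\rho^2h^2}{8(k-h)}\le\frac38\rho\kappa.
\]
By~\eqref{eq:rect}, for any fixed $\eta>0$ a round costs at most
\[
m^h\,n^{L+s+\frac38\rho\kappa+\eta+o(1)}=m^kRD\cdot n^{\frac38\rho\kappa+\eta+o(1)}.
\]
By Lemma~\ref{lem:size}, the sum of $m^kRD$ over all sweeps is at most $n^{k-\rho\kappa+o(1)}$. With $\eta=\rho\kappa/16$, the sweeps take $O(n^{k-\rho\kappa/2})$ work in total.

Step (1) costs $n^{7\rho/2+o(1)}$. This is within the bound, since $k-\eps(k,h)>7/2$ for $k\ge4$, and $\rho=1/128$ for $k=3$. Finally, all primes, terms and summands are processed in parallel, and each sweep has a constant number of rounds of logarithmic depth. Together with Lemma~\ref{lem:swap}, this gives polylogarithmic depth.
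\end{proof}

\subsection{Consequences}

The first consequence uses the split-and-list reduction~\cite{Wil05,LVW18}. Because the dependence on $h$ is polynomial, the arity may grow with the input.

\begin{corollary}\label{cor:csp}
Let $2\le h\le N^{1/19}$. Given $M$ constraints of arity at most $h$ on $N$ Boolean variables, we can count, for every $j$, the assignments that satisfy exactly $j$ constraints in time $2^{N-\Omega(N/h^3)}M^{O(1)}$. In particular, this solves Max-$h$-SAT.
\end{corollary}

\begin{proof}
Let $k=2h(h+1)(h+2)^2$, so that $\kappa=h$. Add fewer than $k$ dummy variables to make $N$ divisible by $k$. Split the variables into $k$ equal groups, each with $n=2^{N/k}$ assignments. Assign every constraint to a set $S$ of $h$ groups that contains its variables. Let $A_S(x_S)=2^{(N+1)j}$, where $j$ is the number of constraints assigned to $S$ that $x_S$ satisfies. The required counts are the digits of $Z$ in base $2^{N+1}$. By Theorem~\ref{thm:static}(b), the running time is $M^{O(1)}$ times two to the power
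\[
N-\frac{N}{4(h+1)(h+2)^2}+O(h^6\sqrt N).
\]
The last term is $o(N/h^3)$ for $h\le N^{1/19}$.
\end{proof}

The second consequence concerns ordinary graphs. It uses the connection between tree decompositions and clique sums from~\cite{BS21}.

\begin{corollary}\label{cor:tw}
For every fixed pattern graph of treewidth $w\ge2$, its homomorphisms into an $n$-vertex graph can be counted in $O\big(n^{w+1-1/(8w^2(w+2)^4)}\big)$ work and polylogarithmic depth.
\end{corollary}

\begin{proof}
Start with one factor for each pattern edge, and eliminate the pattern vertices in an order of width $w$. Eliminating $v$ replaces the factors that contain $v$ by their product summed over $v$. The new factor has at most $w$ variables. If it has fewer than $w$, the step takes $O(n^w)$ work. Otherwise, it is a marginal of a clique sum with $h=w$ and $k=w+1$, and Theorem~\ref{thm:static}(a) applies.
\end{proof}

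\section{Parallel Batch-Dynamic $k$-Clique Counting}\label{sec:dynamic}

We now maintain the $k$-clique count of a hypergraph $H$ that starts out empty. Initialization takes $O(n^h)$ work.

\begin{theorem}\label{thm:dynamic}
For fixed $h\ge2$ and $k\ge2h$, a batch of $\Delta$ edge insertions and deletions can be processed in polylogarithmic depth and
\begin{enumerate}[label=(\alph*),topsep=2pt,itemsep=0pt]
\item $\widetilde O(\Delta\,n^{k-h-\eps(k-h,h)})$ worst-case work, if $k>2h$;
\item $\widetilde O(\Delta\,n^{k-h-\delta})$ amortized work, where $\delta=1/(16h^2(h+2)^4)$, if $k=2h$.
\end{enumerate}
\end{theorem}

By sorting, we reduce a batch to the set $\cB$ of edges whose status it changes. We write $\oplus$ for symmetric difference. The algorithm refers to intermediate hypergraphs, in which some prefix of a sequence of disjoint changes has been applied. These are never built. We label each changed edge with its place in the sequence, so that membership in any intermediate hypergraph can be tested in $O(1)$ work.

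\subsection{Our Algorithm}

For an $h$-set $e$, whether or not it is an edge, let $N_H(e)$ be the number of $k$-sets $K\supseteq e$ whose $h$-subsets other than $e$ are all edges of $H$. Inserting or deleting $e$ changes the clique count by $\pm N_H(e)$. Let $N_H(e;J)$ count those sets $K$ that also contain a given vertex set $J$.

\begin{lemma}\label{lem:link}
Let $|J|=j\le h$ and $k-j>h$. The number of $k$-cliques containing $J$, and the values $N_H(e;J)$ for all $e$, can be computed in $O(n^{k-j-\eps(k-j,h)})$ work and polylogarithmic depth.
\end{lemma}

\begin{proof}
Use variables $x_1,\dots,x_{k-j}$ for the vertices of $K\setminus J$. We require that they are distinct, that they avoid $J$, and that every $h$-subset of $K$ is an edge. Each condition involves at most $h$ variables. So we obtain a clique sum with $k-j$ variables that counts each clique $(k-j)!$ times. Its tables take $O(n^h)$ work to build, which is within the bound.

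For the second claim, consider each possible value $J'$ of $e\cap J$, and let $h'=h-|J'|$. Omit the condition that $J'\cup\{x_1,\dots,x_{h'}\}$ is an edge, and take the marginal on $x_1,\dots,x_{h'}$. At any ordering of $e\setminus J$, it equals $(k-j-h')!\,N_H(e;J)$.
\end{proof}

If $k>2h$, we order the batch and apply Lemma~\ref{lem:link} with $J=e$ to all $e\in\cB$ in parallel, each in the hypergraph that precedes its update. Adding the results with their signs proves Theorem~\ref{thm:dynamic}(a). From now on, let $k=2h$. Note that $\eps(k',h)\ge2\delta$ for all $k'>h$.

\myparagraph{Definitions and Data Structures}
Write edges as increasing $h$-tuples. A \defn{class of order $j$}, for $0\le j<h$, consists of all tuples with prescribed vertices in $j$ prescribed positions. A set of edges is \defn{sparse} if it has at most $n^{h-j-\delta}$ members in every class of order $j$. In particular, a sparse set has at most $n^{h-\delta}$ members.

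Besides $H$ and its clique count, we store a \defn{snapshot} hypergraph $H^\circ$, the table $\cT(e)=N_{H^\circ}(e)$ for all $h$-sets $e$, and the list $\cP=H\oplus H^\circ$ of \defn{pending} edges. Between batches, $\cP$ is sparse.

\begin{algorithm}[Processing a batch $\cB$ when $k=2h$]\label{alg:dynamic}
\leavevmode
\begin{enumerate}[label=(\textbf{\arabic*}),topsep=2pt,itemsep=2pt]
\item Let $\cP'=\cP\oplus\cB$. For each proper subset of the $h$ positions in turn, sort $\cP'$ by those positions. Whenever a resulting class, of order $j$, has more than $n^{h-j-\delta}$ members in $\cP'$, remove them as one \defn{bundle}. Let $D_1,\dots,D_q$ be the bundles, and let $J_i$ be the prescribed vertices of $D_i$.
\item Let $H_i^\circ=H^\circ\oplus D_1\oplus\dots\oplus D_i$. For all $i$ in parallel, compute $N_{H^\circ_i}(e;J_i)-N_{H^\circ_{i-1}}(e;J_i)$ for all $e$, using Lemma~\ref{lem:link}. Add these differences to $\cT$.
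\item Let $H_i=H\oplus(\cB\cap D_1)\oplus\dots\oplus(\cB\cap D_i)$. For all $i$ in parallel, count the cliques containing $J_i$ in $H_i$ and in $H_{i-1}$. Add the differences to the clique count.
\item Order the remaining edges of $\cB$, and apply them after $H_q$. For each such edge $e$ in parallel, let $H'$ be the hypergraph that precedes its update. List, without repetition, the $k$-sets $K\supseteq e$ that contain some $f\ne e$ from $\cP\cup\cP'$. Obtain $N_{H'}(e)$ from $\cT(e)$ by replacing the contribution of each listed set in $H_q^\circ$ by its contribution in $H'$. Add $\pm N_{H'}(e)$ to the clique count.
\item Set $H\gets H\oplus\cB$, $H^\circ\gets H^\circ_q$ and $\cP\gets\cP'$.
\end{enumerate}
\end{algorithm}

\subsection{Analysis}

\begin{lemma}
Algorithm~\ref{alg:dynamic} maintains the clique count and the data structures correctly.
\end{lemma}

\begin{proof}
After step (1), the set $\cP'$ is sparse, the bundles are disjoint, and $(H\oplus\cB)\oplus H_q^\circ=\cP'$. Every edge of $D_i$ contains $J_i$, so changing these edges affects only $k$-sets that contain $J_i$. The sums in steps (2) and (3) therefore telescope. They give $\cT=N_{H_q^\circ}$ and the clique count of $H_q$.

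An edge of $\cB$ that is in no bundle lies in $\cP$ or in $\cP'$. So every $H'$ in step (4) differs from $H\oplus\cB$, and hence from $H_q^\circ$, only inside $\cP\cup\cP'$. A set $K$ that is not listed thus contributes equally to $N_{H'}(e)$ and to $\cT(e)$, and step (4) computes $N_{H'}(e)$ correctly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}(b)]
Steps (1) and (5) take $\widetilde O(\Delta+n^{h-\delta})$ work.

For step (4), fix $e$ and a proper subset $J\subset e$ of size $j$. The edges $f$ with $f\cap e=J$ lie in $O(1)$ classes of order $j$, so $\cP\cup\cP'$ contains $O(n^{h-j-\delta})$ of them. Each has $|e\cup f|=2h-j$, and so extends to at most $n^j$ sets $K$. Scanning $\cP\cup\cP'$, listing these sets and sorting them takes $\widetilde O(n^{h-\delta})$ work per update.

In steps (2) and (3), a bundle of order $j\le h-1$ leaves $2h-j>h$ free vertices. By Lemma~\ref{lem:link}, it costs $O(n^{2h-j-2\delta})$ work, including the $n^h$ additions to $\cT$. It has more than $n^{h-j-\delta}$ members, so this is $O(n^{h-\delta})$ per member. Since $|\cP'|\le|\cP|+|\cB|-\sum_i|D_i|$, the total size of all bundles never exceeds the total number of updates.

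Every step consists of a constant number of sorts, summations and parallel calls to Lemma~\ref{lem:link}. The depth is therefore polylogarithmic.
\end{proof}

\subsection{Optimality of the Threshold}

In the $\mathrm{OuMv}_j$ problem, a set $M\subseteq[n]^j$ is preprocessed in polynomial time. Each online query then gives sets $U_1,\dots,U_j\subseteq[n]$ and asks whether $M$ meets $U_1\times\dots\times U_j$. Jin and Xu~\cite{JX22} conjecture that polynomially many queries require $n^{j-o(1)}$ amortized time each. The case $j=2$ follows from the OMv conjecture~\cite{HKNS15}.

\begin{theorem}\label{thm:lower}
Let $h<k<2h$ and $j=k-h+1$. Suppose that, after polynomial preprocessing, the $k$-clique count can be maintained in $O(n^{k-h-\gamma})$ amortized work per update, for some $0<\gamma\le1$. Then $n^{j-1}$ queries of $\mathrm{OuMv}_j$ can be answered in $O(n^{j-\gamma})$ amortized time each.
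\end{theorem}

\begin{proof}
We have $2\le j\le h$. Use $k$ vertex parts: singletons $\{w_1\},\dots,\{w_{h-1}\}$, and copies $V_1,\dots,V_j$ of $[n]$. Every $h$-set with at most one vertex in each part is an edge, with two exceptions. For $x_i\in V_i$, the set $\{w_1,\dots,w_{h-j},x_1,\dots,x_j\}$ is an edge exactly when $(x_1,\dots,x_j)\in M$, and the set $\{w_1,\dots,w_{h-1},x_i\}$ is an edge exactly when $x_i\in U_i$. There are no other edges.

A $k$-clique has one vertex in each part, so the clique count is $|M\cap(U_1\times\dots\times U_j)|$. Building the hypergraph takes $O(n^j)$ updates, and each query takes $O(n)$ more. Thus $n^{j-1}$ queries cost $O(n^j\cdot n^{j-1-\gamma})$ in total.
\end{proof}

\section{Conclusion}

We have shown that the saving over exhaustive search for $k$-clique counting can be polynomial in the reciprocal of the arity, both statically and under parallel batches of updates. We have also identified $k=2h$ as the clique size at which updates become polynomially cheaper than enumeration, subject to the $\mathrm{OuMv}_j$ conjecture for smaller $k$. It remains open whether the saving for $k=h+1$ can be a constant independent of $h$, and whether the saving for large $k$ can be raised from $k/h^3$ to $k/h$.

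\end{document}
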